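\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}
\theoremstyle{definition}
\newtheorem*{defi}{Definition}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\grad}{grad}

\title[Rotating black holes with positive cosmological constant]{On the uniqueness of rotating black holes with positive cosmological constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Carter--Robinson uniqueness theorem for positive cosmological constant: a stationary and axisymmetric vacuum region between two non-degenerate spherical horizons belongs to the Kerr--de Sitter family or to its rotating Nariai limit. No smallness condition is imposed. Using the lapse as a test variation, we show that the smaller horizon and the two halves of the larger one minimize area in the axisymmetric class. We attach warped ends to these three surfaces, and compare any two solutions through a holomorphic map into the resulting space.
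\end{abstract}

\maketitle

\section{Introduction and main results}

Let $M=[0,1]\times S^2$, with the action of $O(2)$ that fixes the poles of $S^2$, and let $\varphi$ be the longitude. An invariant Riemannian metric on $M$ has the form $g=\gamma+Xd\varphi^2$, where $\gamma$ is a metric on the orbit space $Q$. Given invariant functions $V$ and $\Omega$, consider the Lorentzian metric
\begin{equation}\label{metric}
\mathbf g=-V^2dt^2+\gamma+X(d\varphi-\Omega\,dt)^2 .
\end{equation}
This is the standard form of a stationary and axisymmetric vacuum space-time \cite{Car73}. We normalize the cosmological constant to be $\Lambda=3$.

\begin{defi}
A \emph{stationary system} is a smooth invariant triple $(g,V,\Omega)$ on $M$ such that
\begin{itemize}
\item[$i)$] $V>0$ and $Ric_{\mathbf g}=3\mathbf g$ over the interior of $M$;
\item[$ii)$] $V=0$ and $dV\neq0$ on $\partial M$; and
\item[$iii)$] the even extensions of $g$ and $\Omega$, and the odd extension of $V$, are smooth on the double of $M$.
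\end{itemize}
Two systems are \emph{equivalent} if their metrics (\ref{metric}) agree after a diffeomorphism of $Q$ and a substitution $(t,\varphi)\mapsto(c_1t,\varphi+c_2t)$, $c_1\neq0$.
\end{defi}

Conditions $ii)$ and $iii)$ say that the boundary spheres $\partial_1M$ and $\partial_2M$ are the bifurcation surfaces of smooth non-degenerate Killing horizons. We number them so that their areas satisfy $A_1\le A_2$. Their surface gravities are the constants $\kappa_i=|dV|$ on $\partial_iM$, and $J$ denotes the Komar angular momentum.

Two families of examples are known. Put $\Xi=1+a^2$ and
\[
W=r^2+a^2\cos^2\theta,\quad \Delta_\theta=1+a^2\cos^2\theta,\quad \Delta_r=(r^2+a^2)(1-r^2)-2mr .
\]
A \emph{Kerr--de Sitter system} is the region between two simple positive roots of $\Delta_r$, where $\Delta_r>0$, in the metric
\[
W\Big(\frac{dr^2}{\Delta_r}+\frac{d\theta^2}{\Delta_\theta}\Big)+\frac{\Delta_\theta\sin^2\theta}{\Xi^2W}\big(a\,dt-(r^2+a^2)d\varphi\big)^2-\frac{\Delta_r}{\Xi^2W}\big(dt-a\sin^2\theta\,d\varphi\big)^2 .
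\]
If instead $r$ is fixed at a positive multiple root of $\Delta_r$, the near-horizon limit (see \cite{KunLuc}) gives the Einstein metrics
\begin{equation}\label{nhg}
W\Big(-b^2dt^2+dx^2+\frac{d\theta^2}{\Delta_\theta}\Big)+\frac{\alpha^2\Delta_\theta\sin^2\theta}{W}\Big(d\varphi+\frac{2ar}{\alpha}\Big(\int b\,dx\Big)dt\Big)^2 .
\end{equation}
Here $\alpha=(r^2+a^2)/\Xi$, and $b(x)>0$ is any solution of $b''=cb$ with $c=1-a^2-6r^2$. When $c<0$, the region between two consecutive zeroes of $b$ is a \emph{rotating Nariai system}. We allow $a=0$ in both families. The uniqueness problem asks whether there are other stationary systems.

For $\Lambda=0$, the corresponding problem was solved by Carter \cite{Car71} and Robinson \cite{Rob}; see also \cite{Maz}, \cite{Wei} and, for several horizons, \cite{HKWX}. These proofs start from the fact that $V\sqrt X$ is harmonic on $Q$. This provides Weyl coordinates common to all solutions, in which the equations decouple into a harmonic map problem and a quadrature. Neither the coordinates nor the decoupling survive when $\Lambda\neq0$.

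For $\Lambda>0$ and $J\neq0$, the uniqueness theorems known to us are perturbative or conditional. Hintz \cite{Hin} proved that stationary solutions close to Schwarzschild--de Sitter are slowly rotating Kerr--de Sitter metrics. Fang \cite{Fan} obtained uniqueness by unique continuation, under additional hypotheses at or near the two horizons. Neither author assumes axial symmetry. In the static case, Borghini, Chru\'sciel and Mazzieri \cite{BCM} proved uniqueness under a hypothesis on the maximum set of $V$. The Riemannian analogue, the uniqueness of toric Einstein metrics on $S^2\times S^2$ and $\mathbb{CP}^2\#\overline{\mathbb{CP}}{}^2$, was recently established by Li and Sun \cite{LiSun} and by Broder and Lafuente \cite{BroLaf}. They apply maximum principles to the self-dual Weyl tensor, which is not real in Lorentzian signature.

Our main result solves the problem.

\begin{thmA}
Let $(g,V,\Omega)$ be a stationary system.
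\begin{itemize}
\item[$i)$] If $A_1<A_2$, it is equivalent to a Kerr--de Sitter system.
\item[$ii)$] If $A_1=A_2$, it is equivalent to a rotating Nariai system.
\end{itemize}
\end{thmA}

\begin{rmk}
No Killing field is required to be timelike throughout the region, and neither horizon is assumed to be cosmological. The number of horizons matters: LeFloch and Rozoy \cite{LeFRoz} and McCormick \cite{McC} constructed static axisymmetric solutions with three or more. We do not address degenerate horizons, or the question whether stationarity implies axial symmetry.
\end{rmk}

Theorem A rests on a comparison between two arbitrary systems.

\begin{thmB}
Let $(g,V,\Omega)$ and $(\hat g,\hat V,\hat\Omega)$ be stationary systems with $|\hat J|\ge|J|$. Then
\[
\kappa_1A_1\log\frac{\hat A_1}{A_1}+\kappa_2A_2\log\frac{\hat A_2}{A_2}\le0 .
\]
\end{thmB}

When $|\hat J|=|J|$ the two systems can be exchanged, so that $\hat A_1=A_1$ forces $\hat A_2=A_2$. Uniqueness then comes from the case of equality.

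One step of the proof is taken from Ambrozio's work on static three-manifolds \cite{Amb}. Following Galloway \cite{Gal}, he moves surfaces with speed $V$ to drive area minimizers into the boundary. He also forms a warped product with the first Dirichlet eigenfunction $V$, and solves a conformal problem on that auxiliary space in order to estimate $\sum\kappa_iA_i$. We carry out the first of these three steps in the presence of rotation, and the other two have analogues in our proof. Our warping functions are first eigenfunctions on pieces of the horizons, as in \cite{FisSch} and in the collars of Mantoulidis and Schoen \cite{ManSch}. Our conformal problem is a nonlinear Riemann--Hilbert problem.

The role of the Bochner formula of \cite{Amb} is played by the convexity of the energy of maps into the hyperbolic plane. This convexity underlies \cite{Maz}, \cite{Wei} and \cite{SchZho}, and was used on a single horizon, with $\Lambda>0$, by Bryden and Khuri \cite{BryKhu}. The new point is to compare two solutions through a holomorphic map chosen to control the area elements of the horizons. This map replaces the Weyl coordinates.

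Section 2 recalls the reduced equations, and Section 3 derives a divergence inequality from them. In Section 4 we prove the minimizing properties of the horizons. The auxiliary space is built in Section 5 and the holomorphic map in Section 6. Theorems B and A are proved in Sections 7 and 8. An elementary lemma on critical points is left to the appendix.

\section{General properties of stationary systems}

The fixed set of $\varphi\mapsto-\varphi$ in the double of $M$ is a smooth torus made of four reflected copies of $Q$. Its conformal flat metric is invariant under the reflections. We may therefore write
\[
Q=\{z=x+iy:\ 0\le x\le L,\ 0\le y\le\pi\},\qquad \gamma=e^{2\sigma}|dz|^2,
\]
with $\sigma$ smooth and even across each side. The horizons are $H_1=\{x=0\}$ and $H_2=\{x=L\}$. The axes are $\Gamma^-=\{y=0\}$ and $\Gamma^+=\{y=\pi\}$. Derivatives, norms and integrals on $Q$ are Euclidean unless indicated otherwise. Set
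\[
\rho=V\sqrt X,\qquad q=X\gamma=e^{2\nu}|dz|^2 .
\]
The area of an invariant surface is $2\pi$ times the $q$-length of its profile. In particular, $H_i$ has $q$-length $\ell_i=A_i/2\pi$.

We recall the reduction of the Einstein equations along $\partial_\varphi$ (see \cite{Ger}, \cite{Wei}), keeping the cosmological term. The form $\rho^{-1}X^2*d\Omega$ is closed, and its primitive $\omega$ is the twist potential. Regard $\Psi=(\omega,X)$ as a map into the hyperbolic plane, with metric $g_{\mathbb H}=X^{-2}(d\omega^2+dX^2)$. The Busemann function $B=-\log X$ satisfies $\Hess B=g_{\mathbb H}-dB^2\geq0$. The metric $\mathbf q=-\rho^2dt^2+q$ has Ricci tensor $\frac12\Psi^*g_{\mathbb H}+6X^{-1}\mathbf q$, and the tension field of $\Psi$ with respect to $\mathbf q$ is $6X^{-1}\grad B$. If $K$ is the Gaussian curvature of $q$, this means that
\begin{align}
\Delta\rho&=-6e^{2\sigma}\rho,\label{eqrho}\\
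\dv(\rho\,d\Psi)&=6e^{2\sigma}\rho\,\grad B,\label{eqpsi}\\
\Hess_q\rho&=\rho\big((K-6X^{-1})q-\tfrac12\Psi^*g_{\mathbb H}\big).\label{eqhess}
\end{align}
By (\ref{eqrho}), the trace of (\ref{eqhess}) is $K=\frac14|d\Psi|_q^2+3X^{-1}$, that is,
\begin{equation}\label{eqnu}
-2\Delta\nu=\tfrac12|d\Psi|^2+6e^{2\sigma}.
\end{equation}
Hence, for every $q$-orthonormal basis $\{T,N\}$,
\begin{equation}\label{substatic}
\Hess_q\rho(T,T)+K\rho=\tfrac12\rho\,|d\Psi(N)|^2 .
\end{equation}

Equation (\ref{eqnu}) shows that $d\omega$ is bounded near the interior points of $H_i$. Thus $d\Omega$ vanishes on $H_i$, the form $V^{-1}d\Omega$ is smooth, and $\omega$ is smooth and even across $H_i$. By (\ref{eqhess}), $|d\rho|_q=|dV|_g=\kappa_i$ is constant on $H_i$. Since $d\omega=O(\sin^3y)$, the potential $\omega$ is constant on each axis, and the difference of the two constants is $8J$. Reversing $t$ if necessary, we assume from now on that $J\ge0$ and that $\omega=\pm4J$ on $\Gamma^\pm$.

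To describe the parameters of the examples, let
\[
j(\alpha)=\frac\alpha2\sqrt{(1-\alpha)(1-3\alpha)},\qquad \alpha_*=\frac{3-\sqrt3}{6}.
\]
The function $j$ increases on $[0,\alpha_*]$ and decreases to zero on $[\alpha_*,1/3]$.

\begin{lemm}\label{examples}
Let $0<\alpha\le1/3$.
\begin{itemize}
\item[$i)$] There is a metric (\ref{nhg}) whose spheres $\{t,x=const\}$ have area $4\pi\alpha$ and angular momentum $j(\alpha)$. Its constant $c$ has the sign of $\alpha_*-\alpha$.
\item[$ii)$] If $0\le J<j(\alpha)$, there is a Kerr--de Sitter system with angular momentum $J$ and $4\pi\alpha=A_1<A_2$.
\end{itemize}
\end{lemm}

\begin{proof}
The horizon at a root $r$ of $\Delta_r$ has area $4\pi(r^2+a^2)/\Xi$ and angular momentum $am/\Xi^2$. For $0<r\le\sqrt\alpha$, take $a^2=(\alpha-r^2)/(1-\alpha)$ and $m=\alpha(1-\alpha)\Xi^2/(2r)$. Then $r$ is a root, the area is $4\pi\alpha$, and
\[
J^2=\frac{\alpha^2(1-\alpha)}4\Big(\frac\alpha{r^2}-1\Big),\qquad r\,\frac{d\Delta_r}{dr}=\Xi\big((2-3\alpha)r^2-\alpha\big).
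\]
For $r^2=\alpha/(2-3\alpha)$ the root is multiple, $J=j(\alpha)$, and
\[
c=\frac{2(1-6\alpha+6\alpha^2)}{(2-3\alpha)(1-\alpha)} .
\]
This proves $i)$. The larger values of $r$ give every $J\in[0,j(\alpha))$. For these, $\Delta_r$ has positive derivative at $r$. It also has a negative root, a root in $[0,r)$ and a root greater than $r$. All four roots are therefore simple, and $ii)$ follows.
\end{proof}

In the conformal coordinates of (\ref{nhg}), with $x$ rescaled so that $0\le y\le\pi$, the pair $(\gamma,\Psi)$ depends only on $y$, and $\rho$ is a constant multiple of $b(x)e^{\nu(y)}$.

\section{The divergence inequality}

Consider a Riemann surface with distinguished boundary arcs $\Gamma^\pm$, a conformal metric $\gamma=e^{2\sigma}|dz|^2$, and a map $\Psi=(\omega,X)$ into the hyperbolic plane defined off these arcs. Define $q$ and $\nu$ as before. If $R$ is the scalar curvature of $\gamma+Xd\varphi^2$, put
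\begin{equation}\label{defE}
E=R-6-\frac{|d\omega|^2_\gamma}{2X^2}=e^{-2\sigma}\big(-2\Delta\nu-\tfrac12|d\Psi|^2\big)-6 .
\end{equation}

\begin{defi}
The pair $(\gamma,\Psi)$ is a \emph{supersolution with angular momentum $J$} if $\sigma\in W^{2,p}_{loc}$ for all finite $p$, $\Psi$ is locally Lipschitz, $E\ge0$, and the following holds. In a holomorphic coordinate in which $\Gamma^\pm=\{y=0\}$, the function $\log(X/y^2)$ is locally Lipschitz, it equals $2\sigma$ at $y=0$, and $\omega=\pm4J+O(y^4)$.
\end{defi}

A stationary system is a supersolution with $E=0$. Supersolutions can be pulled back by holomorphic immersions under which the axes are the preimages of the corresponding axes. Multiplying $\omega$ by a constant in $[0,1]$ does not decrease $E$.

Let $(\gamma,\Psi,\rho)$ come from a stationary system, or from a rectangle in (\ref{nhg}). Let $(\tilde\gamma,\tilde\Psi)$ be a supersolution on the same closed rectangle, with the same angular momentum. Write
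\[
Z=\exp_\Psi^{-1}\tilde\Psi,\quad n=\tilde\nu-\nu,\quad \beta=B(\tilde\Psi)-B(\Psi),\quad \mu=2(\tilde\sigma-\sigma)=2n+\beta,
\]
and define
\begin{align*}
Y&=2n\nabla\rho-2\rho\nabla n-\rho\langle\nabla\Psi,Z\rangle,\\
D&=\tilde Ee^{2\tilde\sigma}+\tfrac12\big|\nabla|Z|\big|^2+6e^{2\sigma}(e^\mu-1-\mu)+6e^{2\sigma}\big(\beta-dB(Z)\big).
\end{align*}
Each of the four terms of $D$ is non-negative, the last one because $B$ is convex.

\begin{prop}\label{divergence}
We have $\dv Y\ge\rho D$, and $Y$ extends continuously by zero to the axes. For a stationary system, with $ds$ the $q$-arclength,
\begin{equation}\label{basic}
\int_Q\rho D\le-2\sum_{i=1}^2\kappa_i\int_{H_i}n\,ds .
\end{equation}
\end{prop}

\begin{proof}
The partial derivatives of $\Psi_t=\exp_\Psi(tZ)$ in $x$ and $y$ are Jacobi fields. Since the curvature of the target is negative,
\[
\frac{d^2}{dt^2}\frac{|d\Psi_t|^2}{2}\ge|\nabla\partial_t\Psi_t|^2\ge\big|\nabla|Z|\big|^2 .
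\]
Therefore $\frac12(|d\tilde\Psi|^2-|d\Psi|^2)\ge\langle d\Psi,\nabla Z\rangle+\frac12|\nabla|Z||^2$. By (\ref{eqrho}), (\ref{eqpsi}), (\ref{eqnu}) and (\ref{defE}),
\begin{multline*}
\rho^{-1}\dv Y=-12ne^{2\sigma}+\tilde Ee^{2\tilde\sigma}+\tfrac12\big(|d\tilde\Psi|^2-|d\Psi|^2\big)+6e^{2\sigma}(e^\mu-1)\\
-6e^{2\sigma}dB(Z)-\langle d\Psi,\nabla Z\rangle .
\end{multline*}
As $2n=\mu-\beta$, the right hand side is at least $D$.

The function $n$ is Lipschitz on $Q$. The components of $Z$ in the frame $\{X\partial_\omega,X\partial_X\}$ are smooth functions of $(\tilde\omega-\omega)/X$ and $\beta$. They are therefore continuous on $Q$, and equal to $(0,-\beta)$ on the axes. There we also have $\rho\nabla\omega/X=0$ and $\rho\nabla\log X=2\nabla\rho$, so that $Y=2(n+\beta)\nabla\rho$. The regularity condition on the axes gives $\mu=-\beta$, that is, $n+\beta=0$.

On a horizon, $Y=2n\nabla\rho$ and the outward derivative of $\rho$ is $-\kappa_ie^\nu$. The divergence theorem gives (\ref{basic}).
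\end{proof}

\begin{rmk}\label{vertical}
Suppose that $\tilde\gamma=\gamma$, that $|Z|$ is constant and that $\beta=dB(Z)$. The function $B$ is affine only along vertical geodesics, so $\tilde\omega=\omega$ and $\tilde X/X$ is constant. If $|d\sqrt{\tilde X}|_{\tilde\gamma}\to1$ as $\tilde X\to0$, then this constant is $1$, because $X$ has the same property. Hence $\tilde\Psi=\Psi$.
\end{rmk}

To deduce Theorem B from (\ref{basic}) we need a lower bound for $\int_{H_i}n\,ds$. The length $\int_{H_i}e^nds$ only gives an upper bound, by Jensen's inequality. The next three sections produce supersolutions for which $n$ is bounded from below pointwise, outside a short interval.

\section{Minimizing properties of the horizons}

Let $d$ be the distance defined by $q$, and let $p$ be the $q$-midpoint of $H_2$. The orbit $p$ divides $\partial_2M$ into two discs $\Sigma^\pm$, which meet $\Gamma^\pm$ respectively. Put $\Sigma^0=\partial_1M$. These three surfaces are totally geodesic. Let $\lambda^0$ and $\lambda^\pm$ be the first eigenvalues of their Jacobi operators $-\Delta_\Sigma-Ric_g(N,N)$, with the Dirichlet condition in the case of the discs.

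\begin{prop}\label{minimizing}
For every stationary system the following holds.
\begin{itemize}
\item[$i)$] $d(\Gamma^-,\Gamma^+)=\ell_1$. The point of $H_i$ at arclength $s$ from one of the axes is at distance $\min\{s,\ell_1+\ell_i-s\}$ from that axis. In particular, $d(p,\Gamma^\pm)=\ell_2/2$.
\item[$ii)$] $\lambda^\pm>0$ and $\lambda^0\ge0$. If $A_1<A_2$, then $\lambda^0>0$.
\end{itemize}
\end{prop}

\begin{proof}
Extend all data to the strip $\mathbb R\times[0,\pi]$ by reflection across the horizons, with $\rho$ odd. The form
\[
\eta=\Big(\int_0^x\rho e^{2\nu}dx\Big)dy
\]
is invariant under these reflections and has bounded $q$-norm. Its differential is $\rho$ times the area form of $q$. For small $\epsilon\neq0$, consider the functional
\[
\mathcal F_\epsilon(C)=\mathrm{length}_q(C)+\epsilon\int_C\eta .
\]
Off the axes it is the length functional of a smooth Finsler metric, uniformly equivalent to $q$. Collapsing each axis to a point turns $Q$ into a compact length space. Hence $\mathcal F_\epsilon$ has a minimizer among the curves in $Q$ from one axis to the other, and among those from an axis to a given point of a horizon. Folding the strip onto $Q$ preserves $\mathcal F_\epsilon$, so these curves also minimize in the strip.

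We claim that, off the axes, a minimizer runs along the horizons. Take a maximal open arc of it that avoids the axes, parametrized by $q$-arclength, with unit tangent $T$ and unit normal $N$. It is smooth, and $\nabla_TN=-\epsilon\rho T$, $\nabla_TT=\epsilon\rho N$ for the appropriate choice of $N$. The second variation gives
\begin{equation}\label{second}
\int\xi'^2-U\xi^2\ge0,\qquad U=K+\epsilon^2\rho^2-\epsilon\,d\rho(N),
\end{equation}
for all compactly supported $\xi$. Along the arc, $\rho''=\Hess_q\rho(T,T)+\epsilon\rho\,d\rho(N)$. Thus (\ref{substatic}) becomes
\[
\rho''+U\rho=\tfrac12\rho|d\Psi(N)|^2+\epsilon^2\rho^3 .
\]
Taking $\xi=\rho\zeta$ in (\ref{second}), which is a variation of the surface with speed $V\zeta$, we get
\[
\epsilon^2\int\rho^4\zeta^2\le\int\rho^2\zeta'^2 .
\]
Each end of the arc lies on an axis or on a horizon. In both cases $\rho^2$ is at most a constant times the arclength to that end; for an axis, note that $\rho^2\le C\sin^2y\le C'd(\cdot,\Gamma^-\cup\Gamma^+)$. Logarithmic cut-off functions $\zeta\to1$ make the right hand side tend to zero. So $\rho$ vanishes along the arc, as claimed.

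Letting $\epsilon\to0$ proves $i)$. For small $\epsilon$ of either sign, the minimizer from $\Gamma^\pm$ to $p$ must be the corresponding half of $H_2$. If $\ell_1<\ell_2$, the minimizer between the axes must be $H_1$. On these arcs $d\rho(N)=\pm\kappa_i$. For one sign of $\epsilon$, inequality (\ref{second}) therefore reads
\[
\int\xi'^2-K\xi^2\ge|\epsilon|\kappa_i\int\xi^2 .
\]
Up to the factor $2\pi$, the left hand side is the second variation of area with speed $\xi/\sqrt X$. First eigenfunctions are invariant, and the poles have zero capacity, so the corresponding eigenvalues are positive. If $\ell_1=\ell_2$, then $H_1$ still minimizes length by $i)$, and $\lambda^0\ge0$.
\end{proof}

\section{The associated space with warped ends}

Let $\Sigma$ be one of $\Sigma^0,\Sigma^-,\Sigma^+$, with first eigenvalue $\lambda$ and positive eigenfunction $u$. On $[0,\infty)\times\operatorname{int}\Sigma$ consider the metric
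\[
u^2d\tau^2+g_\Sigma ,
\]
and extend $X$ and $\omega$ independently of $\tau$. By the Gauss equation, its scalar curvature is $2K_\Sigma-2\Delta_\Sigma u/u=R_g+2\lambda$. Since the normal derivative of $\omega$ vanishes on $\partial M$, we have
\begin{equation}\label{collar}
E=2\lambda
\end{equation}
on the orbit space of this warped product. Denote the three orbit spaces by $C^0,C^-,C^+$. If $dl$ is the $\gamma$-arclength of the profile of $\Sigma$, then $\tau$ and $\int dl/u$ are conformal coordinates on them.

Let $\mathcal T$ be the surface obtained by attaching $C^0,C^-,C^+$ to $Q\setminus\{p\}$ along $\{\tau=0\}$. Its boundary consists of two lines, still denoted by $\Gamma^\pm$. The projections onto $\{\tau=0\}$ define a map $\Pi:\mathcal T\to Q$ which preserves $\Psi$ and increases neither $\gamma$-lengths nor $q$-lengths.

\begin{lemm}
The pair $(\gamma,\Psi)$ is a supersolution on $\mathcal T$ with angular momentum $J$.
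\end{lemm}

\begin{proof}
Double $\mathcal T$ across $\Gamma^\pm$, extending $\sqrt X$ as an odd function. On both sides of each seam, $\gamma$, $\sqrt X$ and $\omega$ are smooth and have vanishing normal derivatives in Fermi coordinates. They are thus of class $C^{1,1}$. Isothermal coordinates are then of class $W^{3,p}$, and in these coordinates $\sigma\in W^{2,p}$ and $\sqrt X\in C^{1,1}$. The conditions on the axes follow, because $|d\sqrt X|_\gamma=1$ there and $\omega=\pm4J+O(X^2)$. Finally, $E\ge0$ by (\ref{collar}) and Proposition \ref{minimizing}.
\end{proof}

We now encode the distances of Proposition \ref{minimizing} in two functions without critical points. Let $P=\{w\in\mathbb C:|\im w|\le1\}$ and $P^+=P\cap\{\im w\ge0\}$.

\begin{defi}
Smooth functions $f_1:P\setminus\{0\}\to\mathbb R/2\pi\mathbb Z$ and $f_2:P\to\mathbb R$ without critical points form an \emph{admissible pair} if:
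\begin{itemize}
\item[$a)$] $f_i(\bar w)=-f_i(w)$. Where $\im w>0$, we have $f_1\in(0,\pi)$ and $f_2>0$. Also $f_1=0$ on $(0,\infty)$ and $f_1=\pi$ on $(-\infty,0)$.
\item[$b)$] On $\{\im w=1\}$, $f_2=1$ and $f_1$ is non-increasing in $\re w$.
\item[$c)$] As $\re w\to\pm\infty$, each $f_i$ converges, with all derivatives, to a function of $\im w$ whose derivative has no zeroes. As $w\to0$, the same holds for $f_1$ in the coordinate $\log w$.
\end{itemize}
\end{defi}

An example is the pair $(\arg\sinh w,\ \im w)$.

\begin{prop}\label{calibration}
For every small $\epsilon>0$ there are a holomorphic embedding of $P^+\setminus\{0\}$ in $\mathcal T$, taking $(0,\infty)$ to $\Gamma^-$ and $(-\infty,0)$ to $\Gamma^+$, and an admissible pair such that, where $\im w>0$,
\begin{equation}\label{calib}
\frac{\ell_1-\epsilon}2\,|d\cos f_1|_q\le1,\qquad \frac{\ell_2-\epsilon}2\,|d(f_2^2)|_q\le1 .
\end{equation}
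\end{prop}

\begin{proof}
Fix a small $\delta>0$. Choose a smooth line $\Theta\subset\mathcal T$ that comes in from infinity in $C^-$, goes around $p$ in $Q$, and leaves through $C^+$. We require it to be a $\tau$-line for large $\tau$, and $\Pi(\Theta)$ to lie within distance $\delta$ of $p$. Then $d(\Theta,\Gamma^\pm)\ge\ell_2/2-\delta$.

The region $\mathcal T_0$ bounded by $\Gamma^-$, $\Theta$ and $\Gamma^+$ is a disc with three ends, each conformal to a half-strip. Map it conformally onto $P^+\setminus\{0\}$, so that the ends in $C^0,C^-,C^+$ go to $0,+\infty,-\infty$. By Schwarz reflection at these three points, $\log w$ on the first end, and $w$ on the other two, are affine functions of the conformal coordinates of the ends, up to errors that decay exponentially with all derivatives. In particular, $q=e^{2\nu}|dw|^2$ with $e^\nu\ge C^{-1}(1+|w|^{-2})\im w$. It follows that
\[
G_1=1-\cos(\arg\sinh w),\qquad G_2=(\im w)^2
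\]
have bounded $q$-gradient.

Consider the $1$-Lipschitz functions
\[
\min\{d(\Pi(\cdot),\Gamma^-),\ell_1\}\qquad\text{and}\qquad\max\{\ell_2/2-2\delta-d(\cdot,\Theta),0\}
\]
on $\mathcal T_0$. By Proposition \ref{minimizing}, the first is independent of $\tau$ and monotone across each end. A path of length at most $\ell_2/2-2\delta$ starting on $\Theta$ stays at distance at least $\delta$ from the axes, so $\tau$ varies by a bounded amount along it. Hence, for large $\tau$, the second function vanishes in $C^0$, and is independent of $\tau$ and monotone in $C^\pm$. On each end, the direction of monotonicity is that of $G_1$ or $G_2$, respectively.

Compose these two functions with non-decreasing $1$-Lipschitz functions, so that they become constant on uniform neighborhoods of each of $\Gamma^-$, $\Gamma^+$ and $\Theta$. This shortens their ranges by $O(\delta)$. Multiply them by $1-\delta$ and smooth them, using a $\tau$-independent mollification far out on the ends. Finally, add a small positive multiple of $G_1$ or $G_2$. We obtain smooth functions $F_i$ with $|dF_i|_q<1$ and minimum $0$, whose maxima are at least $\ell_1-O(\delta)$ and $\ell_2/2-O(\delta)$.

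Off the axes, the critical points of $F_i$ lie in the interior of a compact quadrilateral as in Lemma \ref{morse} of the appendix. For $F_2$ take $\{|\re w|\le k,\ 1/k\le\im w\le1\}$ with $k$ large. For $F_1$ take the part of $\{|w|\ge1/k,\ |\re w|\le k\}$ between two level curves of $G_1$ close to the axes, and round off its two corners on $\{\im w=1\}$.

That lemma yields functions $\chi_i$ without critical points in $\{\im w>0\}$, with $|d\chi_i|_q\le1$ and ranges $[0,m_i]$, where $m_i\ge\max F_i-\delta$. Outside a compact subset of the interior of $P^+$, $\chi_i$ is a smooth function of $F_i$ with positive derivative. Near each axis it is an affine function of $G_i$. Define $f_1$ and $f_2$ by
\[
2\chi_1=m_1(1-\cos f_1),\qquad \chi_2=m_2f_2^2,
\]
and extend them to $P$ as odd functions. They form an admissible pair, and (\ref{calib}) holds if $\delta$ is small enough.
\end{proof}

\section{Solution to a Riemann--Hilbert problem}

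Let $\mathcal H$ be the set of pairs $(h_1,h_2)$ of smooth odd maps on $\mathbb R/2\pi\mathbb Z$ with the following properties. The map $h_1$ is an orientation preserving diffeomorphism of the circle that fixes $0$. The function $h_2$ is real, $|h_2|<1$, and there is $y_*\in(0,\pi)$ such that $h_2'>0$ on $[0,y_*)$ and $h_2'<0$ on $(y_*,\pi]$. The set $\mathcal H$ is path connected: it is convex once $y_*$ is fixed, and $y_*$ can be moved by reparametrization.

\begin{prop}\label{RH}
Let $(f_1,f_2)$ be admissible and let $(h_1,h_2)\in\mathcal H$. For every $L>0$ there is a holomorphic immersion $\phi:[0,L]\times[0,\pi]\to P^+\setminus\{0\}$, smooth up to the boundary, such that $\phi^{-1}((0,\infty))=\Gamma^-$, $\phi^{-1}((-\infty,0))=\Gamma^+$, and
\begin{equation}\label{bc}
f_i\circ\phi=h_i(y)\quad\text{on }H_i,\qquad i=1,2 .
\end{equation}
\end{prop}

\begin{proof}
We use the continuity method, as is customary for such problems (compare \cite{Weg}). Let $\mathcal A=[0,L]\times\mathbb R/2\pi\mathbb Z$, and denote its boundary circles also by $H_i$. By a \emph{solution} we mean a smooth holomorphic map $\phi:\mathcal A\to P$ that has no zero on $H_1$ and satisfies $\phi(\bar z)=\overline{\phi(z)}$ and (\ref{bc}).

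\emph{Step 1. Every solution has the required properties, and $|\im\phi|<1$.}
By $a)$ and the maximum principle, $\im\phi>0$ for $0<y<\pi$. Hence $\phi'\ge0$ on $\{y=0\}$ and $\phi'\le0$ on $\{y=\pi\}$. Since $\phi(0)>0>\phi(i\pi)$, the map $\phi$ is positive on the first segment and negative on the second.

If $\im\phi=1$ at some point, that point lies on $H_1$, because $|h_2|<1$. There $\partial_y\phi$ is real and equals $-\partial_x\im\phi\ge0$. Then $b)$ gives $h_1'\le0$, which is false.

The functions $2iw\,\partial_wf_1$ and $2i\,\partial_wf_2$ have no zeroes and are positive on the real axis. By $c)$, the argument of the first one tends to zero as $w\to0$. Both therefore have continuous arguments that are odd under conjugation. The same is true of $e^{-z}\phi$. Consequently, $2ie^z(\partial_wf_1)\circ\phi$ on $H_1$ and $2i(\partial_wf_2)\circ\phi$ on $H_2$ have smooth arguments that are odd and periodic in $y$. Being odd, their harmonic extension is the imaginary part of a single-valued holomorphic function $S$ on $\mathcal A$, with $S(\bar z)=\overline{S(z)}$. For some smooth positive even functions $e_i$ we then have, along $\phi$,
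\begin{equation}\label{linear}
df_1(\xi)=e_1\im(e^{S-z}\xi)\ \text{ on }H_1,\qquad df_2(\xi)=e_2\im(e^S\xi)\ \text{ on }H_2 .
\end{equation}

Let $\psi=e^S\phi'$. Differentiating (\ref{bc}) shows that $\re(e^{-z}\psi)>0$ on $H_1$, so $\psi$ has winding number $1$ there. On $H_2$, $\re\psi$ has the sign of $h_2'$. Write $\psi(L+iy_*)=it$. If $t\ne0$, the winding number of $\psi$ on $H_2$ is the sign of $t$. If $t\le0$, then for small $\delta>0$ the function $\psi-\delta\sinh(z-L)$ has winding numbers $1$ on $H_1$ and $-1$ on $H_2$. It would have $-2$ zeroes, which is absurd. Thus $t>0$, and by the argument principle $\phi'$ has no zeroes on $\mathcal A$.

\emph{Step 2. Regularity.}
Suppose that $\phi$ is holomorphic, has bounded derivative near a point of $H_i$, and satisfies (\ref{bc}). Then $F=f_i\circ\phi$ has smooth boundary values, and
\[
\Delta F=|\phi'|^2(\Delta f_i)\circ\phi,\qquad \phi'=\frac{\partial_zF}{(\partial_wf_i)\circ\phi}.
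\]
The estimates for the Dirichlet problem bound $F$, and hence $\phi$, in $C^{1,1/2}$. By iteration they bound all derivatives of $\phi$ on a smaller neighborhood. By $c)$ the bounds are uniform on the ends of $P$, provided that for $i=1$ we use the coordinate $\log w$ near $w=0$.

\emph{Step 3. Openness.}
We work with symmetric holomorphic functions whose boundary values are in $W^{2,2}$, and with odd boundary data in $W^{2,2}$. By (\ref{linear}), the linearization of (\ref{bc}) at a solution is equivalent to
\[
\im(e^{-z}\xi)=\sum_{k\ge1}p_k\sin ky\ \text{ on }H_1,\qquad \im\xi=\sum_{k\ge1}q_k\sin ky\ \text{ on }H_2,
\]
for $\xi=\sum_{k\in\mathbb Z}a_ke^{kz}$ with real coefficients. Put $b_k=e^{kL}a_k$. The squared norm of $\xi$ is equivalent to $\sum_{k\ge1}k^4(b_k^2+a_{1-k}^2)$, and the system is equivalent to
\[
a_{1-k}=a_{1+k}-p_k,\qquad b_k-e^{-(2k+2)L}b_{k+2}=q_k-e^{-kL}p_{k+1}\qquad(k\ge1).
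\]
The operator in the second equation differs from the identity by an operator of norm at most $e^{-4L}$. So the linearization is an isomorphism. By the implicit function theorem and Step 2, the data for which a solution exists form an open subset of $\mathcal H$.

\emph{Step 4. Closedness.}
Let $\phi_k$ be solutions whose data converge smoothly in $\mathcal H$. Since $\im\phi_k$ is bounded, $\phi_k'$ is bounded on compact subsets of the interior. We claim that it is also bounded near $H_2$, and that near $H_1$ it is bounded with respect to the complete metric $(1+|w|^{-2})|dw|^2$ on $P\setminus\{0\}$.

Suppose that the claim fails near $H_i$. The usual point selection gives rescalings $\phi_k(z_k+\delta_k\zeta)$, with $\delta_k\to0$, whose derivative has norm $1$ at $\zeta=0$ and at most $2$ on larger and larger discs, intersected with the domain. If $\phi_k(z_k)\to\infty$, translate the maps horizontally. If $i=1$ and $\phi_k(z_k)\to0$, take logarithms and then translate; the imaginary parts remain bounded, since $|\arg\phi_k-y|<\pi$. By Step 2, a subsequence converges smoothly to a non-constant holomorphic function $\psi$ with bounded imaginary part, defined on the plane or on a closed half-plane.

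The plane is excluded by Liouville's theorem. So $\psi$ is defined on a half-plane. If the maps were translated, $c)$ shows that $\im\psi$ is constant on the boundary, and hence everywhere, a contradiction. Otherwise $\psi$ maps the boundary into a component of a level set of $f_i$. This component is not a closed curve, because $f_i$ has no critical points. By $c)$, it does not run twice into the same end. Its image under $\tanh(w/2)$ therefore has as closure a Jordan arc or a point, which is a polynomially convex set. By the Phragm\'en--Lindel\"of principle, the bounded function $\tanh(\psi/2)$ takes all its values in that set, and so it is constant. This proves the claim.

As $\phi_k(0)>0>\phi_k(i\pi)$, the maps $\phi_k$ are bounded, and a subsequence converges uniformly to a holomorphic function $\phi$. It is not constant, because it satisfies (\ref{bc}) on $H_2$. On $H_1$ the quotient $\phi_k'/\phi_k$ is bounded, so $\phi$ vanishes there identically or nowhere. The first case is impossible. By Step 2, $\phi$ is a solution.

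\emph{Step 5. A first solution.}
For small $\delta>0$, the map $\phi=\delta e^z$ is a solution for the data $h_1=f_1(\delta e^{iy})$ and $h_2=f_2(\delta e^{L+iy})$. These data belong to $\mathcal H$, by $c)$ and because $h_2/\delta$ tends smoothly to a positive multiple of $\sin y$. Since $\mathcal H$ is path connected, a solution exists for all data.
\end{proof}

\section{Proof of Theorem B}

Let $\hat{\mathcal T}$ be the space associated to the second system. If $\hat J>J$, multiply its twist potential by $J/\hat J$. Given $\epsilon>0$, take the embedding and the admissible pair that Proposition \ref{calibration} provides for $\hat{\mathcal T}$.

Let $s_i(y)$ be the $q$-arclength from $\Gamma^-$ along the horizon $H_i$ of the first system. Fix a smooth even convex function $\vartheta$ with $\vartheta''(0)>0$ and $\vartheta(t)=|t|$ for $|t|\ge1$. Define $h_1$ and $h_2$ on $[0,\pi]$ by
\[
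1-\cos h_1=\frac{2s_1}{\ell_1},\qquad h_2^2=1-2\epsilon\,\vartheta\Big(\frac{s_2/\ell_2-1/2}{\epsilon}\Big).
\]
The functions $s_i$ have smooth even extensions across $y=0$ and $y=\pi$, with non-degenerate critical points there. Hence the odd extensions of $h_1$ and $h_2$ form a pair in $\mathcal H$.

Proposition \ref{RH} gives a holomorphic immersion $\phi_\epsilon:Q\to\hat{\mathcal T}$. The pull-back $(\tilde\gamma,\tilde\Psi)$ is a supersolution on $Q$ with angular momentum $J$, and $e^{\tilde\nu}=|\partial_y\phi_\epsilon|_{\hat q}$. Differentiating (\ref{bc}) and using (\ref{calib}), we find
\[
e^n\ge\frac{\hat\ell_1-\epsilon}{\ell_1}\ \text{ on }H_1,\qquad e^n\ge\frac{\hat\ell_2-\epsilon}{\ell_2}\,\Big|\vartheta'\Big(\frac{s_2/\ell_2-1/2}{\epsilon}\Big)\Big|\ \text{ on }H_2 .
\]
The function $\log|\vartheta'|$ is integrable on $\mathbb R$. Therefore (\ref{basic}) gives
\begin{equation}\label{deficit}
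0\le\int_Q\rho D_\epsilon\le-2\sum_{i=1}^2\kappa_i\ell_i\log\frac{\hat\ell_i}{\ell_i}+O(\epsilon).
\end{equation}
Letting $\epsilon\to0$ proves Theorem B. \qed

\medskip
The same estimate yields the rigidity statement that we need.

\begin{prop}\label{rigidity}
Two stationary systems with $J=\hat J$ and $A_1=\hat A_1<A_2=\hat A_2$ are equivalent.
\end{prop}

\begin{proof}
By (\ref{deficit}), each term of $D_\epsilon$ tends to zero in $L^1_{loc}(\operatorname{int}Q)$, and almost everywhere along a subsequence. Consider the bounded functions $\psi_\epsilon=\Pi\circ\phi_\epsilon:Q\to\hat Q\subset\mathbb C$. Where $\phi_\epsilon$ takes values in $\operatorname{int}\hat Q$, the map $\psi_\epsilon$ is holomorphic and $\psi_\epsilon^*\hat\gamma=\tilde\gamma$. On the three warped ends, $E$ is bounded below by a positive constant, by (\ref{collar}) and Proposition \ref{minimizing}. Since $\Pi$ does not increase lengths,
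\[
|\partial_{\bar z}\psi_\epsilon|^2+|\psi_\epsilon^*\hat\gamma-\tilde\gamma|\le C\tilde Ee^{2\tilde\sigma}\le CD_\epsilon\quad\text{almost everywhere.}
\]
By the interior estimate for $\partial_{\bar z}$, a subsequence of $\psi_\epsilon$ converges in $W^{1,2}_{loc}$ to a holomorphic map $\psi$. The third term of $D_\epsilon$ shows that $\tilde\gamma\to\gamma$ almost everywhere. So $\psi^*\hat\gamma=\gamma$. In particular $\psi$ is open, and maps into $\operatorname{int}\hat Q$.

Along a further subsequence, $\tilde\Psi=\hat\Psi\circ\psi_\epsilon$ converges almost everywhere to $\hat\Psi\circ\psi$. For this limit, the second term of $D_\epsilon$ and the Poincar\'e inequality show that $|Z|$ is constant. The fourth term shows that $\beta=dB(Z)$. By Remark \ref{vertical}, $\hat\Psi\circ\psi=\Psi$.

Exchanging the two systems, we obtain a holomorphic local isometry $\hat\psi:\operatorname{int}\hat Q\to\operatorname{int}Q$. The iterates of $\hat\psi\circ\psi$ are local isometries of $\gamma$, so they cannot converge to a constant. By the Schwarz lemma and the Denjoy--Wolff theorem, $\hat\psi\circ\psi$ is an automorphism. The same holds for $\psi\circ\hat\psi$. Thus $\psi$ is an isometry, and we use it to identify the two orbit spaces.

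Now $\rho$ and $\hat\rho$ are positive solutions of (\ref{eqrho}) that vanish on the boundary. They are first Dirichlet eigenfunctions of $\Delta_\gamma$, and hence proportional. After rescaling $t$ we have $\hat V=V$. Since $\hat\omega=\omega$, the difference $\hat\Omega-\Omega$ is then constant.
\end{proof}

\section{Proof of Theorem A}

Fix a stationary system and write $A_1=4\pi\alpha$. We must first show that its parameters lie in the range of the examples. The following is a version of the area--angular momentum inequality of Gabach Cl\'ement, Reiris and Simon \cite{GRS} (see also \cite{BryKhu}). We include a proof because we need the strict inequality.

\begin{lemm}\label{range}
Let $\alpha_0=\min\{\alpha,\alpha_*\}$. Then $J\le j(\alpha_0)$, and the inequality is strict if $A_1<A_2$.
\end{lemm}

\begin{proof}
Assume that $J\ge j(\alpha_0)$. Take the metric (\ref{nhg}) with parameter $\alpha_0$ on the rectangle $[-1,1]\times[0,\pi]$. Since $c\ge0$, we may choose $\rho=\cosh(kx)e^{\nu(y)}$, where $k\ge0$ and $k=0$ if $\alpha_0=\alpha_*$. As supersolution take a piece of the end $C^0$ of the given system, in conformal coordinates of width $\pi$, with twist potential multiplied by $j(\alpha_0)/J$.

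Both pairs are independent of $x$, so the $x$-component of $Y$ is $2n\,\partial_x\rho$. Moreover, $\int e^\nu dy=2\alpha_0$ and $\int e^{\nu+n}dy=2\alpha$. Proposition \ref{divergence} and Jensen's inequality give
\[
\int\rho D\le4k\sinh k\int_0^\pi ne^\nu dy\le8\alpha_0\,k\sinh k\,\log\frac\alpha{\alpha_0}=0 .
\]
Hence
\[
\tilde E=2\lambda^0+\Big(1-\frac{j(\alpha_0)^2}{J^2}\Big)\frac{|d\omega|_\gamma^2}{2X^2}
\]
vanishes, where the last factor is computed on $\partial_1M$. So $J=j(\alpha_0)$ and $\lambda^0=0$. By Proposition \ref{minimizing}, $A_1=A_2$.
\end{proof}

By Lemma \ref{range}, there is a unique $\alpha_N\in[\alpha_*,1/3]$ with $j(\alpha_N)=J$. For every $\alpha'\in[\alpha_N,1/3]$ with $\alpha'>\alpha_*$, Lemma \ref{examples} gives a rotating Nariai system with areas $4\pi\alpha'$ and angular momentum at most $J$. Its two surface gravities are equal. Taking it as the first system in Theorem B, we get $A_1A_2\le(4\pi\alpha')^2$. Hence
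\begin{equation}\label{product}
A_1A_2\le(4\pi\alpha_N)^2 .
\end{equation}

\begin{proof}[Proof of Theorem A]
$i)$ Let $A_1<A_2$. We claim that $J<j(\alpha)$. If $\alpha\le\alpha_*$, this is Lemma \ref{range}. Otherwise $\alpha_*<\alpha<\alpha_N$ by (\ref{product}), and $j(\alpha)>j(\alpha_N)=J$.

By Lemma \ref{examples} there is a Kerr--de Sitter system with $\hat J=J$ and $\hat A_1=A_1$. Theorem B gives $\hat A_2\le A_2$. With the two systems exchanged, it gives $A_2\le\hat A_2$. By Proposition \ref{rigidity}, the systems are equivalent.

$ii)$ Let $A_1=A_2$, so that $\alpha\le\alpha_N$ by (\ref{product}). Let $(\hat\gamma,\hat\Psi)$ be the pair on $\mathbb R\times[0,\pi]$ given by (\ref{nhg}) with parameter $\alpha_N$. Let $\hat s(y)$ be the $\hat q$-arclength along a vertical segment, and define odd diffeomorphisms $v_i$ of the circle by
\[
\hat s(v_i(y))=\frac{\alpha_N}{\alpha}\,s_i(y),\qquad0\le y\le\pi .
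\]
Let $v$ be the harmonic function on $[0,L]\times\mathbb R$ with $v=v_i$ on $H_i$ and with $v-y$ odd and $2\pi$-periodic in $y$. By the maximum principle, $v_y>0$. A holomorphic function $\phi$ with $\im\phi=v$ is therefore an immersion of $Q$ into the strip, and it pulls $(\hat\gamma,\hat\Psi)$ back to a supersolution with angular momentum $J$. On both horizons,
\[
e^n=\frac{\alpha_N}\alpha\,\frac{|\nabla v|}{v_y}\ge1 .
\]

By (\ref{basic}), $D=0$ in $Q$ and $n=0$ on the horizons. So $v_x$ vanishes on the horizons, and hence everywhere. Thus $v=y$ and $\phi$ is a translation. From $D=0$ and Remark \ref{vertical} we get $(\gamma,\Psi)=(\hat\gamma,\hat\Psi)$ on $Q$.

It remains to identify $\rho$. By (\ref{eqrho}) it is the first Dirichlet eigenfunction of $-\Delta-6e^{2\sigma(y)}$ on $Q$, with eigenvalue zero. Hence $\rho=\sin(\pi x/L)\rho_1(y)$, where $\rho_1$ is the first Dirichlet eigenfunction of $-\partial_y^2-6e^{2\sigma}$, with eigenvalue $-\pi^2/L^2$. Equation (\ref{eqrho}) for the metric (\ref{nhg}) shows that $e^\nu$ is a positive Dirichlet eigenfunction of the same operator, with eigenvalue $b''/b$ in the rescaled coordinate $x$. Therefore $c<0$, and $\rho$ is a multiple of $b(x)e^{\nu}$ with $b=\sin(\pi x/L)$. Finally, $\rho$ and $\Psi$ determine $\Omega$ up to a constant. The system is equivalent to a rotating Nariai system.
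\end{proof}

\appendix

\section{Removing critical points with a gradient bound}

\begin{lemm}\label{morse}
Let $\mathcal R$ be a compact smooth quadrilateral with a continuous metric. Let $F$ be a smooth function on $\mathcal R$ with $|dF|<1$ and without critical points on $\partial\mathcal R$. Assume that $F$ attains its minimum exactly on the bottom side and its maximum exactly on the top side, and that it has positive derivative along the two lateral sides.

Given $\delta>0$, there are a smooth function $\check F$ without critical points, equal to $F$ near $\partial\mathcal R$, and a smooth function $k:\mathbb R\to\mathbb R$ with $0<k'\le1$, such that $|d(k\circ\check F)|\le1$. Moreover, $k'=1$ outside a compact subset of $(\min F,\max F)$ of measure less than $\delta$.
\end{lemm}

\begin{proof}
After a small perturbation supported in the interior, we may assume that $F$ is a Morse function. Cover its critical values by finitely many open intervals, with disjoint closures in $(\min F,\max F)$ and total length less than $\delta/2$.

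A regular level set meets each lateral side once. It therefore has exactly one component that is an arc, and these arcs are ordered by their levels. The arcs at the levels outside the chosen intervals fill finitely many disjoint bands. On these bands we put $\check F=F$.

The gap between two consecutive bands is a quadrilateral, and corresponds to one of the chosen intervals $I$. Near the boundary of the gap, $F$ is the second component of a diffeomorphism onto a neighborhood of the boundary in $[0,1]\times\bar I$. After shrinking the neighborhood, such a map extends to a diffeomorphism of the gap onto $[0,1]\times\bar I$. On the gap we let $\check F$ be its second component.

Finally, choose $k'$ so small on the closed intervals $\bar I$ that $k'(\check F)|d\check F|\le1$ on the gaps, and equal to $1$ outside slightly larger intervals.
\end{proof}

\end{document}
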